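\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bp}{\mathbf{p}}

\title{Gallagher's theorem on fibres of the middle third Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be the natural probability measure on the middle third Cantor set. We prove that for \emph{every} real number $\alpha$, $\mu$ almost every $x$ satisfies
$$\liminf_{n\to\infty}\, n(\log n)^2\,\|n\alpha\|\,\|nx\|=0.$$
This is Littlewood's conjecture at Gallagher's rate. For Lebesgue measure it is a theorem of Beresnevich, Haynes, and Velani. Our main result is a fully inhomogeneous version, with any number of factors and a lower bound of the expected order for the number of solutions. It applies to all missing digit measures, however small their dimension.
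\end{abstract}

\section{Introduction}

Metric Diophantine approximation describes the rational approximations of a typical real number. In 1984 Mahler \cite{Mah} asked what can be said about numbers in the middle third Cantor set $C$. Write $\mu_C$ for the natural probability measure on $C$. The guiding expectation is that a $\mu_C$ typical point behaves like a Lebesgue typical point unless the problem is tied to base three.

Two basic cases of this expectation are now theorems. B\'enard, He, and Zhang \cite{BHZ} proved Khintchine's theorem for self-similar measures on the line. For approximation by dyadic rationals, Allen, Chow, and Yu \cite{ACY} took the first steps towards a conjecture of Velani. Baker \cite{Bak} obtained a polynomial rate, with moving targets and a count of solutions, and Chow and Yu \cite{CY2} have recently proved the conjecture. The dyadic problem expresses Furstenberg's principle that base two and base three are independent.

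In this paper we treat the multiplicative problem. Here the role of base two is played by the continued fraction of an arbitrary real number. Littlewood conjectured that $\liminf n\|n\alpha\|\|nx\|=0$ for all $\alpha,x\in\R$, where $\|\cdot\|$ is the distance to $\Z$. Gallagher \cite{Gal} showed that for Lebesgue almost every pair one may insert the factor $(\log n)^2$, and no higher power of $\log n$. Beresnevich, Haynes, and Velani \cite{BHV} proved that this factor may be inserted for every $\alpha$ and Lebesgue almost every $x$. Such statements are called fibre theorems. Their theory was developed by Chow \cite{Cho} and by Chow and Technau \cite{CT}.

We call $\alpha=(\alpha_1,\ldots,\alpha_k)\in\R^k$ \emph{multiplicatively Diophantine} if, for every $\epsilon>0$,
$$n\|n\alpha_1\|\cdots\|n\alpha_k\|\geq n^{-\epsilon}\quad\text{for all large } n.$$
In other words, $\alpha$ is not very well multiplicatively approximable. This holds for Lebesgue almost every $\alpha$. When $k=1$ it holds for all badly approximable numbers and all algebraic irrationals. The following is a special case of the main fibre theorem for Lebesgue measure.

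\begin{thm}[\cite{CT}]\label{CTthm}
Let $\alpha\in\R^k$ be multiplicatively Diophantine and let $\delta_1,\ldots,\delta_k,\gamma\in\R$. Let $\psi$ be non-increasing with $\sum\psi(n)(\log n)^k=\infty$. Then for Lebesgue almost every $x$ there are infinitely many $n$ with
$$\|n\alpha_1-\delta_1\|\cdots\|n\alpha_k-\delta_k\|\,\|nx-\gamma\|<\psi(n).$$
\end{thm}

Less is known when $x$ is drawn from a fractal. Einsiedler, Katok, and Lindenstrauss \cite{EKL} proved Littlewood's conjecture outside a set of dimension zero. This covers every $\alpha$ and $\mu_C$ almost every $x$, but without a rate. Pollington and Velani \cite{PV} gained one logarithm when $\alpha$ is badly approximable; see also \cite{PVZZ}. Their method needs a measure whose Fourier transform decays, and that of $\mu_C$ does not. Chow and Yu \cite{CY1} proved analogues of Gallagher's theorem for missing digit measures of sufficiently large Fourier $\ell^1$ dimension, a condition that $\mu_C$ fails (see \cite{CVY}).

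Our result needs no hypothesis on dimension. Let $b\geq2$ be an integer. A \emph{digit measure} is the law $\mu$ of $\sum_{j\geq1}X_jb^{-j}$, where the $X_j$ are independent, uniformly bounded real random variables, and there are $\lambda,c_0>0$ such that
\begin{equation}\label{digit}
|\E\, e^{2\pi i tX_j}|\leq \exp(-c_0\|\lambda t\|^2)\qquad\text{for all } t\in\R \text{ and } j\geq 1.
\end{equation}
Inequality \eqref{digit} holds if each $X_j$ takes two values at distance $\lambda$ with probabilities bounded below. Thus every non-atomic self-similar measure whose contraction ratios all equal $1/b$ is a digit measure. In particular, so is $\mu_C$. Our main result is the following.

\begin{thm}\label{Main}
Let $\mu$ be a digit measure and let $k\geq1$. There is $c=c(\mu,k)>0$ with the following property. Let $\alpha\in\R^k$ be multiplicatively Diophantine, let $\delta_1,\ldots,\delta_k\in\R$, and let $(\gamma_n)$ be any real sequence. Let $\psi:\mathbb N\to(0,\infty)$ be such that $n\psi(n)$ is non-increasing and
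\begin{equation}\label{div}
\sum_{n=1}^\infty\psi(n)(\log n)^k=\infty.
\end{equation}
Then for $\mu$ almost every $x$, and all sufficiently large $N$,
$$\#\Big\{n\leq N:\ \|nx-\gamma_n\|\prod_{i=1}^k\|n\alpha_i-\delta_i\|<\psi(n)\Big\}\geq c\sum_{n\leq N}\psi(n)(\log n)^k.$$
\end{thm}

Condition \eqref{div} cannot be weakened, whatever the value of $\alpha$. Indeed, take $\gamma_n=\gamma$ constant. For fixed $x$, the set of $(\delta_1,\ldots,\delta_k,\gamma)\in[0,1)^{k+1}$ for which $n\ge2$ is a solution has measure $O((\psi(n)+n^{-2})(\log n)^k)$. If the series converges, the Borel--Cantelli lemma and Fubini's theorem show that, for almost all shifts, $\mu$ almost every $x$ has finitely many solutions. We do not prove a convergence statement for prescribed shifts. Note also that our monotonicity assumption, which is Khintchine's original one, is stronger than that of Theorem \ref{CTthm}.

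When the $\delta_i$ vanish, Gallagher's rate holds on every fibre.

\begin{cor}\label{Cor1}
Let $\mu$ be a digit measure and let $\alpha_1,\ldots,\alpha_k,\gamma$ be arbitrary real numbers. Then for $\mu$ almost every $x$,
$$\liminf_{n\to\infty}\, n(\log n)^{k+1}\|n\alpha_1\|\cdots\|n\alpha_k\|\,\|nx-\gamma\|=0.$$
\end{cor}

This is trivial if $\alpha$ is not multiplicatively Diophantine. Otherwise it follows from Theorem \ref{Main} with $1/\psi(n)=n(\log n)^{k+1}\log\log n$ for large $n$.

Theorem \ref{Main} also gives an inhomogeneous form of Gallagher's divergence theorem on many planar fractals. These include $C\times C$, the Sierpi\'nski carpet, and self-affine examples.

\begin{cor}\label{Cor2}
Let $a,b\geq2$ be integers. Suppose that $\mathcal D\subset\{0,\ldots,a-1\}\times\{0,\ldots,b-1\}$ meets at least two columns, and has at least two points in each column that it meets. Let $(Y_j,X_j)$ be independent and identically distributed with support $\mathcal D$. Put $y=\sum Y_ja^{-j}$ and $x=\sum X_jb^{-j}$. If $\delta,\gamma\in\R$ and $\psi$ is as in Theorem \ref{Main} with $k=1$, then almost surely
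$$\|ny-\delta\|\,\|nx-\gamma\|<\psi(n)\quad\text{for infinitely many } n.$$
\end{cor}

To see this, note that $y$ is almost surely multiplicatively Diophantine, by the convergence half of Khintchine's theorem for self-similar measures \cite{BHZ}. Conditionally on $(Y_j)$, the law of $x$ is a digit measure with $\lambda=(b-1)!$.

We now describe the proof. As in \cite{Bak}, which builds on Cassels \cite{Cas}, we show that the Fourier transform of $\mu$ is rarely large and then estimate a mean and a variance. As in \cite{BHV,Cho,CT}, the denominators come from Bohr sets. We use only very thin Bohr sets. These still account for a positive proportion of the series \eqref{div}, and their elements have far more digits than are needed to specify them. The main new step, Lemma \ref{good}, shows that many disjoint blocks of digits each determine an element of such a set. It follows that the large Fourier coefficients lie on a small number of lines. Blocks of geometrically increasing length appear in the work of Stewart \cite{Ste} and in \cite{CY2}. The use of a sparse large spectrum in this subject is in the spirit of Yu \cite{Yu}.

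\medskip
\noindent\textbf{Notation.} We put $e(t)=e^{2\pi it}$. The symbols $O$, $\ll$ and $\asymp$ have their usual meanings, and their constants depend only on $\mu$ and $k$. Terms $o(\cdot)$ refer to $T\to\infty$, at a rate that may depend on all the fixed data. The \emph{content} of an integer vector is the greatest common divisor of its entries. We will use the divisor bound: a non-zero integer of size $b^{O(T)}$ has at most $b^{o(T)}$ divisors.

\section{Proof of Theorem \ref{Main}}

The proof has three parts. We first locate the large Fourier coefficients and choose the denominators. We then estimate the mean and variance of a counting function at one scale. Finally we sum over scales.

Fix the data of Theorem \ref{Main}. We may assume that all $\alpha_i$ and $\delta_i$ lie in $[0,1)$. Throughout, $T$ is a large integer. Since $\alpha$ is multiplicatively Diophantine,
\begin{equation}\label{dio}
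|n|\prod_{i=1}^k\|n\alpha_i\|\geq b^{-o(T)}\qquad\text{for } 1\leq|n|\leq b^{10T}.
\end{equation}
Write $x=\sum_{j\geq1}X_jb^{-j}$ and $x_T=\sum_{j\leq10T}X_jb^{-j}$. Let $\E_T$ denote expectation conditional on $X_1,\ldots,X_T$. By \eqref{digit}, for $h\in\Z$ we have
\begin{equation}\label{Phi}
|\E_T\,e(hx_T)|\leq\Phi(h):=\exp\Big(-c_0\sum_{T<j\leq10T}\|\lambda hb^{-j}\|^2\Big).
\end{equation}

\subsection{Preliminary lemmas}

The first lemma is a standard count of the kind used by Erd\H{o}s \cite{Erd} and Kahane \cite{Kah}.

\begin{lemma}\label{EK}
Let $L$ be a positive integer and let $0<M\leq L$. Consider the real numbers $y$ such that $\|b^ty\|\geq1/(2b)$ for at most $M$ integers $t\in[0,L)$. They can be split into at most $(2ebL/M)^M$ classes so that $\|y-y'\|<b^{-L}$ whenever $y$ and $y'$ are in the same class.
\end{lemma}

\begin{proof}
Let $y_t\in[-1/2,1/2)$ be congruent to $b^ty$ modulo $1$. The integer $d_t=by_t-y_{t+1}$ satisfies $|d_t|\leq b$, and it vanishes if $|y_t|<1/(2b)$. Moreover
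$$y_0=\sum_{t<L}d_tb^{-t-1}+b^{-L}y_L.$$
We may therefore classify $y$ by the word $d_0\ldots d_{L-1}$. The number of words that occur is at most $\sum_{m\leq M}\binom Lm(2b)^m\leq(2ebL/M)^M$.
\end{proof}

For an integer $s$ and a real number $R>0$, define the Bohr set
$$B^0_s(R)=\{h\in\Z:\ |h|\leq b^{s+R},\ \|h\alpha_i\|\leq b^{R-s/k}\text{ for } 1\leq i\leq k\}.$$
Put $K=50(k+1)$. Given a positive integer $D$, we say that $s$ is \emph{$D$-good} if
$$\|\lambda hb^{D-s}\|\geq b^{-KD}\qquad\text{for all non-zero } h\in B_s^0\big(D/(k+2)\big).$$
Roughly speaking, this means that none of the numbers $\lambda h$ has a run of $KD$ zero digits starting about $D$ places after its leading digit. This can fail for particular $s$, as it does when $\alpha$ has a convergent whose denominator is a power of $b$ and $\lambda=1$. The next lemma shows that it cannot fail for most $s$.

\begin{lemma}\label{good}
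Fix $\epsilon>0$. Let $T$ be large and let $D$ be an integer with $\epsilon T\leq D\leq T/K$. Then at least half of the integers $s\in[2T,3T)$ are $D$-good.
\end{lemma}

\begin{proof}
Put $R=D/(k+2)$. By \eqref{dio}, every non-zero $h\in B^0_s(R)$ satisfies
\begin{equation}\label{lower}
|h|\geq b^{s-(k+1)R}\qquad\text{and}\qquad\|h\alpha_1\|\geq b^{-s/k-(k+1)R}.
\end{equation}
Suppose that $s$ and $s'=s+\Delta$ lie in $[2T,3T)$, that $0<\Delta\leq40D$, and that neither is $D$-good. We claim that $\Delta\leq3D$.

There are non-zero $h\in B_s^0(R)$ and $h'\in B^0_{s'}(R)$, and integers $a,a'$, such that
$$\lambda h=b^{s-D}(a+\eta),\qquad \lambda h'=b^{s'-D}(a'+\eta'),\qquad|\eta|,|\eta'|<b^{-KD}.$$
By \eqref{lower} and the definition of the Bohr sets, $1\leq|a|,|a'|\leq b^{2D}$. Consider the integer
$$n=ah'-a'b^{\Delta}h.$$
We have $\lambda n=b^{s'-D}(a\eta'-a'\eta)$, so $|n|\leq b^{s+\Delta+2D-KD}$. For each $i$ we also have
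$$\|n\alpha_i\|\leq|a|\,\|h'\alpha_i\|+|a'|b^\Delta\|h\alpha_i\|\leq b^{3D+\Delta-s/k}.$$
Hence
$$|n|\prod_{i=1}^k\|n\alpha_i\|\leq b^{43(k+1)D-KD}\leq b^{-D},$$
and \eqref{dio} forces $n=0$.

Now $|a'|b^\Delta\|h\alpha_1\|\leq b^{43D-s/k}<1/2$, so this quantity equals $\|a'b^\Delta h\alpha_1\|$. Using \eqref{lower} and $n=0$, we get
$$b^{\Delta-s/k-(k+1)R}\leq\|a'b^\Delta h\alpha_1\|=\|ah'\alpha_1\|\leq b^{2D+R-s/k}.$$
Thus $\Delta\leq2D+(k+2)R=3D$, as claimed.

So among any $40D$ consecutive values of $s$, at most $4D$ fail to be $D$-good. The range $[2T,3T)$ is covered by at most $T/(20D)$ such runs. Hence at most $T/5$ values fail.
\end{proof}

To accommodate the shifts we add a coordinate. Let $B_s(R)$ be the set of $\bu=(u_0,h,p_1,\ldots,p_k)\in\Z^{k+2}$ such that
$$|u_0|\leq b^R,\qquad|h|\leq b^{s+R},\qquad|h\alpha_i-u_0\delta_i-p_i|\leq b^{R-s/k}\quad(1\leq i\leq k).$$
We write $h(\bu)$ for the second coordinate of $\bu$. Given $\bw\in\Z^{k+2}$ with first coordinate $w_0\neq0$, put
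$$\pi_\bw(\bu)=w_0\bu-u_0\bw.$$
This linear map has kernel $\R\bw$, and it is injective on the hyperplane $u_0=1$.

The next lemma is our description of the large Fourier coefficients.

\begin{lemma}\label{spectrum}
There are $\epsilon\in(0,1/100)$ and $I\in\mathbb N$, depending only on $\mu$ and $k$, with the following property. For large $T$, and $Q=\lfloor\epsilon T\rfloor$, there exist
\begin{itemize}
\item an integer $s\in[2T,3T)$;
\item a non-empty set $\mathcal W$ of at most $I$ primitive vectors $\bw\in\Z^{k+2}$ with $w_0\neq0$;
\item a set $\mathcal Z\subset\mathcal W\times\Z^{k+2}$ with at most $b^{Q/4}$ elements,
\end{itemize}
such that every $\bu\in B_s(8Q)$ with $\Phi(h(\bu))\geq b^{-8Q}$ satisfies $\pi_\bw(\bu)=\bz$ for some $(\bw,\bz)\in\mathcal Z$. All entries of these vectors $\bw$ and $\bz$ have size at most $b^{O(T)}$.
\end{lemma}

\begin{proof}
Put $R=8Q$, and for $i\geq1$ put
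$$D_i=3(k+2)(K+2)^iR,\qquad L_i=(K+1)D_i=D_{i+1}-D_i.$$
We choose the constants in the following order. Take $A=A(b,k)$ with $2eb\,iL_i/R\leq A^i$ for all $i$. Take $\sigma\in(0,1)$ with $(A/\sigma)^\sigma\leq b^{1/40}$. Take $I$ with
$$\tfrac12\sigma\log I>C_1:=4b^2c_0^{-1}\log b.$$
Finally, take $\epsilon$ so small that $D_{I+1}\leq T$.

Lemma \ref{good} applies to each of $D_1,\ldots,D_I$. By averaging, there is $s\in[2T,3T)$ such that the set $G=\{i\leq I: s\text{ is }D_i\text{-good}\}$ satisfies
$$\sum_{i\in G}\frac1i\geq\frac12\log I.$$

Let $\bu\in B_s(R)$, put $h=h(\bu)$, and suppose that $\Phi(h)\geq b^{-R}$. By \eqref{Phi}, at most $C_1R$ integers $j\in(T,10T]$ satisfy $\|\lambda hb^{-j}\|\geq1/(2b)$. The intervals $(s-D_{i+1},s-D_i]$, for $i\leq I$, are disjoint and lie in $(T,10T]$. By the choice of $I$, there is $i\in G$ whose interval contains at most $\sigma R/i$ of these $j$.

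For this $i$ we apply Lemma \ref{EK} to $y=\lambda hb^{D_i-s}$, with $L=L_i$ and $M=\sigma R/i$. The number of classes is at most
$$(A^i/\sigma)^{\sigma R/i}\leq(A/\sigma)^{\sigma R}\leq b^{R/40}.$$
Taking all $i$ together, the vectors $\bu$ under consideration fall into at most $Ib^{R/40}\leq b^{Q/4}$ classes. Two vectors in a class with index $i$ differ by an element of
$$\mathcal K_i=\{\bu\in B_s(R+1):\ \|\lambda h(\bu)b^{D_i-s}\|<b^{-L_i}\}.$$

We claim that $\mathcal K_i$ lies on a line. First observe that
\begin{equation}\label{vanish}
\text{if } \bu\in B_s(3R),\ \ u_0=0\ \text{ and }\ \|\lambda h(\bu)b^{D_i-s}\|<b^{-KD_i},\ \text{ then } \bu=0.
\end{equation}
Indeed, $3R\leq D_i/(k+2)$ and $s$ is $D_i$-good, so $h(\bu)=0$. The remaining coordinates then vanish because $b^{3R-s/k}<1$.

By \eqref{vanish}, every non-zero element of $\mathcal K_i$ has non-zero first coordinate. If $\bu,\bu'\in\mathcal K_i$, then $u_0'\bu-u_0\bu'$ satisfies the hypotheses of \eqref{vanish}, since $2b^{R+1-L_i}\leq b^{-KD_i}$. So $u_0'\bu=u_0\bu'$. Therefore $\mathcal K_i\subset\Z\bw_i$ for a primitive vector $\bw_i$ with non-zero first coordinate and entries of size at most $b^{O(T)}$. If $\mathcal K_i=\{0\}$ we take $\bw_i=(1,0,\ldots,0)$.

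The map $\pi_{\bw_i}$ takes a single value $\bz$ on each class with index $i$. We let $\mathcal W=\{\bw_i:i\in G\}$, and let $\mathcal Z$ consist of the resulting pairs $(\bw_i,\bz)$.
\end{proof}

From now on $\epsilon,I,Q,s,\mathcal W$ and $\mathcal Z$ are as in Lemma \ref{spectrum}. We next choose the denominators.

\begin{lemma}\label{family}
For large $T$ there is a set of integers $\cN\subset[b^{2T},b^{4T}]$, and for each $n\in\cN$ a vector $\bv_n=(1,n,\bp)\in B_s(3Q)$, such that the weights
$$\omega_n=\Big(n\prod_{i=1}^k\|n\alpha_i-\delta_i\|\Big)^{-1}$$
have the following properties.
\begin{enumerate}
\item[(i)] $b^{-3Q}\leq\omega_n\leq b^{-Q}$ for all $n\in\cN$, and $\sum_{n\in\cN}\omega_n\asymp T^{k+1}$.
\item[(ii)] For every affine line $\ell\subset\R^{k+2}$, we have $\sum_{\bv_n\in\ell}\omega_n\leq b^{-Q/2+o(T)}$.
\item[(iii)] For all $n\in\cN$ and $\bw\in\mathcal W$, the vector $\pi_\bw(\bv_n)$ is non-zero and has content at most $8I$.
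\end{enumerate}
\end{lemma}

\begin{proof}
Let $N,\rho_1,\ldots,\rho_k$ be integer powers of $2$ with
$$b^{s+2Q}\leq N\leq\tfrac12b^{s+3Q},\qquad b^{-(s+Q)/k}\leq\rho_i\leq\tfrac12b^{-s/k}.$$
There are $\asymp T^{k+1}$ choices. To each we attach the \emph{cell} consisting of those $(n,\bp)\in\Z^{k+1}$ with
$$N\leq n<2N,\qquad\rho_i\leq n\alpha_i-\delta_i-p_i<2\rho_i\quad(1\leq i\leq k).$$
Here $n$ determines $\bp$ and the cell, and we put $\bv_n=(1,n,\bp)$. Write $V=N\rho_1\cdots\rho_k\geq b^Q$ and $W=V^{1/(k+1)}$. On the cell we have $\omega_n\asymp1/V$ and $b^{-3Q}\leq\omega_n\leq b^{-Q}$.

The linear map
$$(n,\bp)\mapsto W\Big(\frac nN,\frac{n\alpha_1-p_1}{\rho_1},\ldots,\frac{n\alpha_k-p_k}{\rho_k}\Big)$$
sends $\Z^{k+1}$ onto a lattice $\Lambda$ of covolume $1$. It sends the cell onto the points of $\Lambda$ in a cube of side $W$. A non-zero vector of $\Lambda$ with supremum norm at most $1$ has $1\leq|n|\leq N$, and its norm is at least the absolute value of the product of its coordinates. By \eqref{dio}, the first minimum of $\Lambda$ is therefore at least $b^{-o(T)}$. By Minkowski's second theorem, $\Lambda$ has a basis of vectors of length at most $b^{o(T)}$.

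Two facts follow. First, a line contains at most $Wb^{o(T)}$ points of the cell. Since $W/V\leq b^{-Q/2}$, summing over cells proves (ii) for any subset of their union. Second, uniformly for $1\leq g\leq W^{1/2}$, each coset of $g\Z^{k+1}$ has $(1+o(1))Vg^{-k-1}$ points in the cell.

It remains to discard the points that violate (iii). Fix $\bw=(w_0,\bw')\in\mathcal W$. Apart from an initial zero, $\pi_\bw(\bv_n)$ equals $w_0(n,\bp)-\bw'$. If $g$ divides this vector, then $g$ is coprime to $w_0$, because $\bw$ is primitive. So $(n,\bp)$ lies in one prescribed coset of $g\Z^{k+1}$. The number of points in the cell for which the content lies in $(8I,W^{1/2}]$ is thus at most
$$\sum_{g>8I}\frac{2V}{g^2}\leq\frac V{4I}.$$

For larger contents, use coordinates $m_0,\ldots,m_k$ with respect to the basis above. As $\Lambda$ has covolume $1$, the dual basis vectors also have length at most $b^{o(T)}$. So on the cell each $m_j$ ranges over an interval of length at most $Wb^{o(T)}$. The coordinates of $w_0(n,\bp)-\bw'$ are integers $w_0m_j-c_j$ of size at most $b^{O(T)}$, where the $c_j$ are fixed.

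At most one value of $m_0$ gives $w_0m_0=c_0$. For any other value, the content $g$ is one of the $b^{o(T)}$ divisors of $w_0m_0-c_0$, and $g$ determines $m_1$ modulo $g$. Hence at most $VW^{-1/2}b^{o(T)}=o(V)$ points give the zero vector or a content exceeding $W^{1/2}$.

Summing over $\bw\in\mathcal W$, we discard at most $V/4+o(V)$ points. Between $V/2$ and $2V$ points remain in each cell. We let $\cN$ be the set of their first coordinates, and (i) follows.
\end{proof}

\subsection{Integral estimates}

Put $\theta_T=b^{10T}\psi(b^{10T})$, so that $\theta_T\leq\psi(1)$. In this subsection we assume that
\begin{equation}\label{theta}
\theta_T\geq T^{-k-2}.
\end{equation}
For $n\in\cN$ put $r_n=\theta_T\omega_n$, and let
\begin{equation}\label{Psi}
\Psi_T=\sum_{n\in\cN}r_n\asymp\theta_TT^{k+1}.
\end{equation}
Then $T^{-1}\ll\Psi_T\leq b^{o(T)}$. Lemma \ref{family}(i) also gives $\#\cN\leq b^{3Q+o(T)}$.

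Fix once and for all a smooth function $f:\R\to[0,1]$, supported in $(-1/2,1/2)$, with $\kappa=\int f>0$. Define
$$f_n(y)=\sum_{m\in\Z}f\Big(\frac{y-\gamma_n+m}{r_n}\Big)\qquad\text{and}\qquad F_T=\sum_{n\in\cN}f_n(nx_T).$$
For large $T$ we have $0\leq f_n\leq1$. We also have $|n(x-x_T)|\ll b^{-6T}=o(r_n)$. So $f_n(nx_T)>0$ implies $\|nx-\gamma_n\|<r_n$, and hence
$$\|nx-\gamma_n\|\prod_{i=1}^k\|n\alpha_i-\delta_i\|<\frac{\theta_T}{n}\leq\psi(n).$$
Thus $F_T$ is a lower bound for the number of solutions $n\in[b^{2T},b^{4T}]$.

Write $f_n(y)=\sum_{l\in\Z}c_{l,n}e(ly)$. Then $|c_{l,n}|=r_n|\hat f(r_nl)|$. Since $\hat f$ decays faster than any power and $r_n\geq b^{-3Q-o(T)}$, we have
\begin{equation}\label{coeff}
c_{0,n}=\kappa r_n,\qquad|c_{l,n}|\leq r_n,\qquad\sum_l|c_{l,n}|\ll1,\qquad\sum_{|l|>b^{4Q}}|c_{l,n}|\ll b^{-10T}.
\end{equation}
The estimates in the next two lemmas are uniform in $X_1,\ldots,X_T$.

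\begin{lemma}\label{mean}
For large $T$ satisfying \eqref{theta}, we have $\E_TF_T=\kappa\Psi_T+O(b^{-Q/5})$.
\end{lemma}

\begin{proof}
By \eqref{Phi} and \eqref{coeff},
$$|\E_TF_T-\kappa\Psi_T|\leq\sum_{n\in\cN}\ \sum_{0<|l|\leq b^{4Q}}|c_{l,n}|\,\Phi(ln)+O(b^{-T}).$$
The terms with $\Phi(ln)<b^{-8Q}$ contribute $O(b^{-8Q}\#\cN)=O(b^{-Q})$.

For every other term we apply Lemma \ref{spectrum} to $l\bv_n\in B_s(8Q)$. It gives $l\,\pi_\bw(\bv_n)=\bz$ for some $(\bw,\bz)\in\mathcal Z$. Fix this pair. Since $\pi_\bw(\bv_n)\neq0$, the integer $l$ is determined by $n$. Moreover $\pi_\bw(\bv_n)\in\R\bz$, so the vectors $\bv_n$ in question lie on one line. By Lemma \ref{family}(ii), these terms contribute at most $b^{-Q/2+o(T)}$. Summing over the at most $b^{Q/4}$ elements of $\mathcal Z$ completes the proof.
\end{proof}

\begin{lemma}\label{variance}
For large $T$ satisfying \eqref{theta}, we have $\E_T(F_T-\E_TF_T)^2\ll\Psi_T$.
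\end{lemma}

\begin{proof}
Write $n\sim n'$ if $\pi_\bw(\bv_n)$ and $\pi_\bw(\bv_{n'})$ are linearly dependent for some $\bw\in\mathcal W$. By Lemma \ref{family}(iii) and the injectivity of $\pi_\bw$ on $u_0=1$, each $n$ is related to at most $16I^2$ integers $n'$. As $f_{n'}\leq1$, it follows that
\begin{equation}\label{split}
F_T^2\leq16I^2F_T+\sum_{n\not\sim n'}f_n(nx_T)f_{n'}(n'x_T).
\end{equation}

Expand the last sum in Fourier series and apply $\E_T$. The terms with $l=l'=0$ contribute at most $\kappa^2\Psi_T^2$. Up to an error $O(b^{-T})$, the other terms are bounded by
\begin{equation}\label{offdiag}
\sum_{n\not\sim n'}\ \sum_{\substack{|l|,|l'|\leq b^{4Q}\\(l,l')\neq(0,0)}}|c_{l,n}c_{l',n'}|\,\Phi(ln+l'n').
\end{equation}
By symmetry, we may restrict to $l'\neq0$ at the cost of a factor $2$. The terms with $\Phi(ln+l'n')<b^{-8Q}$ contribute $O(b^{-8Q}(\#\cN)^2)=O(b^{-Q})$.

For every other term we apply Lemma \ref{spectrum} to $l\bv_n+l'\bv_{n'}\in B_s(8Q)$. It gives $(\bw,\bz)\in\mathcal Z$ with
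\begin{equation}\label{relation}
l\,\pi_\bw(\bv_n)+l'\,\pi_\bw(\bv_{n'})=\bz.
\end{equation}
Fix $(\bw,\bz)$ and $n$. Since $n\not\sim n'$, each $n'$ admits at most one pair $(l,l')$ satisfying \eqref{relation}. Taking the exterior product with $\pi_\bw(\bv_n)$ gives
$$l'\,\pi_\bw(\bv_n)\wedge\pi_\bw(\bv_{n'})=\pi_\bw(\bv_n)\wedge\bz.$$
The left side is non-zero. The right side is fixed, and has integer entries of size at most $b^{O(T)}$. By the divisor bound there are at most $b^{o(T)}$ possible values of $l'$.

For each such $l'$, equation \eqref{relation} confines $\pi_\bw(\bv_{n'})$ to a line, and hence confines $\bv_{n'}$ to a line. By Lemma \ref{family}(ii), the terms with our fixed $(\bw,\bz)$ and $n$ contribute at most $r_nb^{-Q/2+o(T)}$. Summing over $n$ and $\mathcal Z$, we find that \eqref{offdiag} is $O(b^{-Q/5})$.

Combining this with \eqref{split} and Lemma \ref{mean}, we obtain
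$$\E_TF_T^2-(\E_TF_T)^2\leq16I^2\kappa\Psi_T+O(b^{-Q/6}).$$
Since $\Psi_T\gg T^{-1}$, the lemma follows.
\end{proof}

\subsection{Completing the proof of Theorem \ref{Main}}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $T_m=10^m$. Let $\mathcal M$ be the set of $m$ such that $T_m$ satisfies \eqref{theta} and is large enough for the preceding lemmas. Put
$$S_M=\sum_{m\in\mathcal M,\ m\leq M}\Psi_{T_m}.$$
Since $n\psi(n)$ is non-increasing,
$$\sum_{b^{T_{m+1}}<n\leq b^{T_{m+2}}}\psi(n)(\log n)^k\ll\theta_{T_m}T_m^{k+1}.$$
For $m\in\mathcal M$ the right side is $O(\Psi_{T_m})$, by \eqref{Psi}. For large $m\notin\mathcal M$ it is at most $10^{-m}$. So \eqref{div} implies that $S_M\to\infty$, and that for large $M$
\begin{equation}\label{compare}
\sum_{n\leq b^{T_{M+2}}}\psi(n)(\log n)^k\ll S_M.
\end{equation}

The random variable $F_{T_m}$ depends only on $X_1,\ldots,X_{T_{m+1}}$. Hence the variables
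$$Z_m=F_{T_m}-\E_{T_m}F_{T_m}\qquad(m\in\mathcal M)$$
are martingale differences. By Lemma \ref{variance},
$$\sum_{m\in\mathcal M}\frac{\E Z_m^2}{S_m^2}\ll\sum_{m\in\mathcal M}\frac{\Psi_{T_m}}{S_m^2}<\infty.$$
The martingale convergence theorem shows that $\sum Z_m/S_m$ converges almost surely. By Kronecker's lemma, $S_M^{-1}\sum_{m\leq M}Z_m\to0$ almost surely. The errors in Lemma \ref{mean} are summable over $m$, so almost surely
\begin{equation}\label{slln}
\sum_{m\in\mathcal M,\ m\leq M}F_{T_m}\sim\kappa S_M\qquad\text{as } M\to\infty.
\end{equation}

Given a large $N$, choose $M$ with $b^{T_{M+1}}\leq N<b^{T_{M+2}}$. The intervals $[b^{2T_m},b^{4T_m}]$ with $m\leq M$ are disjoint and lie in $[1,N]$. So the left side of \eqref{slln} is at most the number of solutions $n\leq N$. The theorem now follows from \eqref{compare} and \eqref{slln}.
\end{proof}

\end{document}
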